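\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\reccr}{\overline{\mathrm{cr}}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cF}{\mathcal{F}}

\title{Triangles and Ellipses are Extremal\\ in Sylvester's Problem for Every $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Choose $n$ points independently and uniformly from a convex region of the plane. Sylvester's problem asks for the probability that they are in convex position, or equivalently that the rectilinear drawing of $K_n$ they span has $\binom n4$ crossings. In 1917 Blaschke showed that for $n=4$ this probability is smallest for triangles and largest for ellipses. Marckert and Rahmani settled $n=5$ in 2021 and conjectured the same answer for every $n$. We prove the conjecture and show that there are no other extremal regions. We also prove that ellipsoids are the only maximizers for every $n\ge d+2$ in every dimension $d\ge2$. The upper bound comes from writing a conditional probability as a mixed volume. The lower bound is combinatorial. We close with some open questions.
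\end{abstract}

\section{Introduction and History}

In 1864 Sylvester asked for the chance that four random points in the plane are the corners of a convex quadrilateral. He received conflicting answers, because the chance depends on the region from which the points are taken; see \cite{Pf89}. The question then became one of finding the regions that make it smallest and largest.

Four points are in convex position exactly when the rectilinear drawing of $K_4$ on them has a crossing. Likewise, $n$ points are in convex position exactly when the drawing of $K_n$ on them has the largest possible number of crossings.

\begin{definition}
Let $K\subset\R^d$ have finite positive volume, and choose $n$ points independently and uniformly from $K$. For $1\le k\le n$, let $q_{n,k}(K)$ be the probability that each of the first $k$ points is a vertex of the convex hull of all $n$. The \textbf{probability of convex position} is $q_n(K)=q_{n,n}(K)$.
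\end{definition}

These numbers are invariant under invertible affine maps. A \textbf{convex body} is a compact convex set with nonempty interior. Blaschke \cite{Bl17} proved that every planar convex body $K$ satisfies
\begin{equation}\label{eq:blaschke}
\frac23=q_4(\text{triangle})\le q_4(K)\le q_4(\text{ellipse})=1-\frac{35}{12\pi^2}.
\end{equation}
His theorem leaves two questions: what happens when the region is not convex, and what happens when there are more than four points?

\subsection{General Regions}

Scheinerman and Wilf \cite{ScWi94} showed that the infimum of $q_4$ over all open planar regions of finite area is
$\overline\nu^*=\lim_{n\to\infty}\reccr(K_n)/\binom n4$,
where $\reccr$ is the rectilinear crossing number. Brodsky, Durocher, and Gethner \cite{BDG01}, whose paper is our starting point, proved that $\reccr(K_{10})=62$ and deduced that $\overline\nu^*>0.3001$. Later work gave $0.37997<\overline\nu^*<0.38045$ \cite{ACFLS12,ADFGH20}. We do not determine $\overline\nu^*$ or improve these bounds. Our subject is the second question, which we answer completely for convex regions of the plane.

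\subsection{More Points: $q_n(K)$}

Valtr \cite{Va96} computed $q_n$ for the triangle, Marckert \cite{Ma17} gave a recursion for the disk, and B\'ar\'any \cite{Ba99} found the limit of $n^2q_n(K)^{1/n}$ for each planar convex body.

The closest earlier work is that of Marckert and Rahmani \cite{MaRa21}. They conditioned on the abscissas of the points and obtained a polynomial formula for the conditional probability. With it they proved the analogue of \eqref{eq:blaschke} for $n=5$, and they conjectured it for all $n$. Marckert and Morin \cite{MaMo24} studied a variant in which the points must be in convex position together with a flat floor. In $\R^d$, Groemer's theorem on the expected volume of a random polytope \cite{Gr74} says that ellipsoids maximize $q_{n,1}$, and hence $q_{d+2}$. We know of no earlier proof of either planar inequality for any $n\ge6$.

\begin{theorem}\label{thm:plane}
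For every $n\ge4$ and every convex body $K\subset\R^2$,
\[
q_n(\text{\rm triangle})\le q_n(K)\le q_n(\text{\rm ellipse}).
\]
Equality holds on the left only for triangles and on the right only for ellipses.
\end{theorem}

\begin{theorem}\label{thm:space}
Let $d\ge2$, $n\ge d+2$, and $1\le k\le n$. Every convex body $K\subset\R^d$ satisfies $q_{n,k}(K)\le q_{n,k}(\text{\rm ball})$. When $k=n$, equality holds only for ellipsoids.
\end{theorem}

\section{Outline of the Proof}

We follow the plan of Blaschke and of Marckert and Rahmani. Slide the vertical chords of $K$ until they are centred on a horizontal hyperplane (\emph{Steiner symmetrization}) or until they stand on it (\emph{shaking}). The task is to show, for every $n$, that the first operation does not decrease $q_n$ and that, in the plane, the second does not increase it.

\begin{enumerate}
\item Fix the vertical chords on which the points lie. Colour a point \emph{red} if it is on the upper hull and \emph{blue} if it is on the lower hull.
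\item The height vectors that realize a given colouring form a coordinate projection of a convex set that does not depend on the colouring. The sum over all colourings is therefore a single mixed volume. The Alexandrov--Fenchel inequality then gives the result for symmetrization.
\item In the plane, expand the same sum multilinearly in the upper and lower boundaries of $K$. Shaking transfers every factor that comes from the lower boundary to the upper chain.
\item We show that this transfer does not increase any coefficient. An induction removes the factors one at a time, fixing the colours of some points as it goes. What remains is an inequality about colourings, which we prove by a sweep from right to left.
\item Repeated symmetrization leads to a ball, and repeated shaking turns a polygon into a triangle.
\end{enumerate}

\section{Convex Position Toolbox}

\subsection{Definitions}

Choose a direction, call it vertical, and write
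\[
K=\{(x,y): x\in\bar K,\ g(x)\le y\le f(x)\},
\]
where $\bar K\subset\R^{d-1}$ is the projection of $K$, $f$ is concave, and $g$ is convex. A tuple $\bx=(x_1,\dots,x_n)$ is \textbf{generic} if its points are interior to $\bar K$ and any $d$ of them are affinely independent. For such a tuple and almost every $y\in\R^n$, no $d+1$ of the points $(x_i,y_i)$ lie on a hyperplane.

Let $\Phi^k_\bx(K)$ be the volume of the set of $y\in\prod_i[g(x_i),f(x_i)]$ for which the first $k$ of the points $(x_i,y_i)$ are vertices of the convex hull of all $n$. Put $\Phi_\bx=\Phi^n_\bx$. By Fubini's theorem,
\begin{equation}\label{eq:fubini}
q_{n,k}(K)\,\vol(K)^n=\int_{\bar K^n}\Phi^k_\bx(K)\,d\bx .
\end{equation}
By dominated convergence, $\Phi^k_\bx(K)$ is continuous at every generic $\bx$, and $q_{n,k}$ is continuous on convex bodies in the Hausdorff metric.

We write $V$ for the mixed volume of nonempty compact convex sets, and $M[n]$ for $n$ copies of the argument $M$. Mixed volume is monotone and Minkowski linear in each argument. We use four more classical facts; see \cite[Chapters 5, 7, and 10]{Sch14}.

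\begin{itemize}
\item[(F1)] Let $e_1,\dots,e_s$ be orthonormal in $\R^{n+s}$, and let $\pi$ be the projection onto their orthogonal complement. Then
$\vol_n(\pi M)=\frac{(n+s)!}{n!}V(M[n],[0,e_1],\dots,[0,e_s])$.
\item[(F2)] For nonempty compact convex sets in $\R^{n+s}$, the function
\[
t\mapsto V\bigl(((1-t)M_0+tM_1)[n],Z_1,\dots,Z_s\bigr)^{1/n}
\]
is concave on $[0,1]$. This is the general Brunn--Minkowski theorem, a consequence of the Alexandrov--Fenchel inequality.
\item[(F3)] Every convex body has a sequence of successive Steiner symmetrals that converges to a ball.
\item[(F4)] If the midpoints of every family of parallel chords of a convex body lie in a hyperplane, then the body is an ellipsoid.
\end{itemize}

\subsection{Chains}

For the rest of this section $d=2$. A \textbf{node} is a point of $(0,1)$. For a multiset $S$ with elements $0\le a_1\le\dots\le a_s\le1$, let
\[
J(S)=a_1(a_2-a_1)\cdots(a_s-a_{s-1})(1-a_s),\qquad J(\emptyset)=1.
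\]
We write $+$ for the union of multisets and $-$ for the removal of elements. Note that $J(S)=0$ if $S$ has a repeated element or contains $0$ or $1$.

Let $\cF$ be the cone of nonnegative concave functions on $[0,1]$. It contains
\[
\lambda(x)=1-x,\qquad \rho(x)=x,\qquad
\tau_a(x)=\min(a,x)\bigl(1-\max(a,x)\bigr)\quad(0\le a\le 1).
\]
We have $\tau_0=\tau_1=0$. For a node $a$, the \textbf{tent} $\tau_a$ vanishes at $0$ and $1$, and its slope drops by $1$ at $a$. If $a<p<b$, then
\begin{equation}\label{eq:tent}
\tau_p=\frac{b-p}{b-a}\,\tau_a+\frac{p-a}{b-a}\,\tau_b\qquad\text{outside the open interval }(a,b).
\end{equation}

Let $S$ be a finite set of nodes. A \textbf{chain} on $S$ is a function $\sum_{a\in S}\kappa_a\tau_a$ with all $\kappa_a\ge0$. The chains on $S$ are exactly the concave polygonal functions that vanish at $0$ and $1$ and bend only at nodes of $S$. Every $F\in\cF$ agrees on $S$ with a unique chain on $S$, its \textbf{interpolant}, and this chain is at most $F$ on all of $[0,1]$.

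The map from $\kappa$ to the values of the chain on $S$ has determinant
\begin{equation}\label{eq:det}
\det\bigl(\tau_a(b)\bigr)_{a,b\in S}=J(S).
\end{equation}
This is clear for $|S|\le1$. Otherwise let $a'<a$ be the last two nodes of $S$. The function $\tau_a-\frac{1-a}{1-a'}\tau_{a'}$ vanishes on $S-a$ and equals $J(S)/J(S-a)$ at $a$, so \eqref{eq:det} follows by induction.

For $F\in\cF$ put
\[
v_S(F)=\vol\Bigl\{\kappa\in[0,\infty)^S:\ \sum_{a\in S}\kappa_a\tau_a\le F\text{ on }S\Bigr\},\qquad v_\emptyset(F)=1 .
\]

Now let $\bx$ be generic. An affine change of the abscissa does not alter $\Phi_\bx$, so assume that the extreme abscissas are $0$ and $1$. The others form a set $X$ of $N=n-2$ nodes. Let $\ell$ be the affine function whose graph joins the leftmost and rightmost points. Up to a null set, the points are in convex position exactly when the vertical distances from $\ell$ of the points above $\ell$ are the values of a chain on their nodes, and the same holds for the points below. By \eqref{eq:det},
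\begin{equation}\label{eq:twochains}
\Phi_\bx(K)=\int_{g(0)}^{f(0)}\!\!\int_{g(1)}^{f(1)}\sum_{S+S'=X}J(S)J(S')\,v_S(f-\ell)\,v_{S'}(\ell-g)\;d\ell(1)\,d\ell(0).
\end{equation}

In a list of arguments, $F^i$ stands for $i$ copies of $F$.

\begin{lemma}[Chain Lemma]\label{lem:chain}
For each set $S$ of $s$ nodes there is a symmetric $s$-linear form $\Pi_S$ on real functions, depending only on their values on $S$, with the following properties.
\begin{enumerate}
\item[(a)] $v_S(F)=\Pi_S(F^s)/s!$ for all $F\in\cF$.
\item[(b)] $\Pi_S(\tau_a,F_2,\dots,F_s)=\Pi_{S-a}(F_2,\dots,F_s)$ for all $a\in S$.
\item[(c)] If $F_1\ge0$ on $S$ and $F_2,\dots,F_s\in\cF$, then $\Pi_S(F_1,\dots,F_s)\ge0$.
\item[(d)] If $S=\{a_1<\dots<a_s\}$, then
$\Pi_S(\lambda^j,\rho^{s-j})=\prod_{i\le j}a_i^{-1}\prod_{i>j}(1-a_i)^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Pi_\emptyset=1$ and use induction on $s$. For $a\in S$, $F\in\cF$, and $t\ge0$, we claim that
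\begin{equation}\label{eq:slice}
v_S(F+t\tau_a)-v_S(F)=\int_0^t v_{S-a}(F+u\tau_a)\,du .
\end{equation}
After a translation, adding $t\tau_a$ to $F$ has the same effect as relaxing $\kappa_a\ge0$ to $\kappa_a\ge-t$. The slice $\kappa_a=-u$ consists of the chains on $S-a$ that are at most $F+u\tau_a$ on $S$. Since $F+u\tau_a\in\cF$, the constraint at $a$ follows from the others. This proves \eqref{eq:slice}.

Consider $v_S(\sum_{a\in S}c_a\tau_a)$ as a function of $c\in[0,\infty)^S$. It vanishes at $c=0$. Raising the coordinates one at a time in \eqref{eq:slice} shows that it is a homogeneous polynomial of degree $s$. By \eqref{eq:det}, the $c_a$ are linear coordinates on the space of functions on $S$. Let $\Pi_S$ be $s!$ times the polarization of this polynomial. Then (a) holds because $F$ agrees on $S$ with its interpolant. Differentiating \eqref{eq:slice} and polarizing gives (b).

For (c), the case $s=1$ is $\Pi_{\{a\}}(F_1)=F_1(a)/\tau_a(a)$. For $s>1$, replace $F_s$ by its interpolant, and use (b) and induction. For (d), observe that $\lambda=\tau_{a_1}/a_1$ and $\rho=\tau_{a_s}/(1-a_s)$ on $S$, and apply (b) repeatedly.
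\end{proof}

By \eqref{eq:tent} and (b), a tent behaves like a coin that walks at random until it occupies a node of $S$. For equally spaced nodes this is the coin-moving description \cite{Pe18} of Postnikov's mixed Eulerian numbers \cite{Po09}. That description guided the argument below.

Next we need two positive expansions of $J$. The first is an instance of the matrix-tree theorem for a path.

\begin{lemma}[Gap Lemma]\label{lem:gap}
Let $X$ be a finite set of nodes.
\begin{enumerate}
\item[(a)] Let $X=U+D$. Call a set of disjoint pairs of nodes of $U$ a \textbf{matching} if the two nodes of each pair are consecutive in $X$. There are numbers $\gamma_{\mathcal M}\ge0$, indexed by the matchings, such that for every partition $U=S+S'$,
\[
J(S+D)J(S'+D)=\sum\gamma_{\mathcal M},
\]
where the sum is over the matchings in which every pair has one node in $S$ and one in $S'$.
\item[(b)] Let $y\in X$ have neighbours $x<y<x'$ in $X\cup\{0,1\}$. There are numbers $\beta_R\ge0$ such that for every $Y\subseteq X-y$,
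\[
J(Y+y)=\sum_{R\subseteq\{x,x'\}}\beta_R\,J(Y+R).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The nodes of $X$ cut $[0,1]$ into intervals, which we call cells. A gap of $S+D$ that contains $t$ nodes of $S'$ consists of $t+1$ cells. There are exactly $t+1$ ways to assign distinct adjacent cells to these $t$ nodes, one for each choice of the unused cell. Writing the length of each gap as the sum of the lengths of its cells, we get
\[
J(S+D)=J(X)\sum_{(I_a)}\ \prod_{a\in S'}|I_a|^{-1},
\]
where the sum is over the injective assignments of an adjacent cell $I_a$ to each $a\in S'$. Multiply this by the corresponding formula for $J(S'+D)$. The result is a sum over those assignments of an adjacent cell to each node of $U$ in which any two nodes that share a cell lie in different parts. The weight of an assignment does not depend on the partition. Now group the assignments by the matching formed by the pairs that share a cell.

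(b) Let $a<y<b$ be the neighbours of $y$ in $Y\cup\{0,1\}$. Put
\[
u=x-a,\quad e=y-x,\quad e'=x'-y,\quad u'=b-x',\quad w=e+e'.
\]
The factors that come from outside $[a,b]$ are common to all terms. After they are removed, the assertion follows from the identity
\[
(u+e)(e'+u')=\frac{ee'}{w}\,(u+w+u')+\frac{e'^2}{w^2}\,u(w+u')+\frac{e^2}{w^2}\,(u+w)u'+\frac{2ee'}{w^3}\,uwu' ,
\]
whose four coefficients do not depend on $Y$.
\end{proof}

\subsection{Configurations}

Let $z$ be an indeterminate. We write $P\succeq Q$ if the polynomial $P-Q$ has no negative coefficient. For a set $S$ of $s$ nodes and a list $\bA$ of $i$ functions, put
\[
\Omega_S(\bA)=\sum_{j=0}^{s-i}z^j\,\Pi_S(\bA,\lambda^j,\rho^{s-i-j}),
\]
which is zero if $i>s$.

\begin{definition}
A \textbf{configuration} consists of disjoint finite sets $U$, $C$, $C'$ of \textbf{free}, \textbf{red}, and \textbf{blue} nodes, and two finite lists $\bA$, $\bB$ of functions in $\cF$. With $D=C+C'$, its \textbf{value} is
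\[
T_{U,C,C'}(\bA\mid\bB)=\sum_{S+S'=U}J(S+D)\,J(S'+D)\,\Omega_{S+C}(\bA)\,\Omega_{S'+C'}(\bB).
\]
\end{definition}

In each term we regard $S$ as red and $S'$ as blue. We shall show that the value is smallest when all the functions are on the red side and all of $D$ is blue. We begin with empty lists.

\begin{lemma}[Recolouring Lemma]\label{lem:recolour}
$T_{U,C,C'}(\emptyset\mid\emptyset)\succeq T_{U,\emptyset,D}(\emptyset\mid\emptyset)$.
\end{lemma}

\begin{proof}
Let $X=U+D$, and let $r_a=(1-a)/a$, which is positive and decreasing in $a$. For $S=\{a_1<\dots<a_s\}$ put
\[
\omega(S)=\sum_{j=0}^sz^jr_{a_1}\cdots r_{a_j}.
\]
By the Chain Lemma, $\Omega_S(\emptyset)=\omega(S)\prod_{a\in S}(1-a)^{-1}$. Every term on either side of our inequality thus contains the factor $\prod_{a\in X}(1-a)^{-1}$, and we may replace $\Omega$ by $\omega$. Note that
\begin{equation}\label{eq:omega}
\omega(a+S)=1+zr_a\,\omega(S)\ \text{ if $a$ is to the left of $S$},\qquad
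\omega(S_1)\succeq\omega(S_2)\ \text{ if }S_1\supseteq S_2 .
\end{equation}

By part (a) of the Gap Lemma, it suffices to fix a matching and prove the inequality for the uniform average over the partitions that separate all its pairs. Divide $X$ into \emph{blocks} of three kinds: single nodes of $D$, unmatched free nodes, and matched pairs. Each free block has two possible colourings, and these are chosen by independent fair coins.

For a final segment of the sequence of blocks, let $P$ and $Q$ be the values of $\omega$ on its red and on its blue nodes. Let $P^0$ and $Q^0$ be the corresponding values after $C$ is recoloured blue. For an expression $\varphi$ in $P$ and $Q$, write
$\delta\varphi=\E[\varphi(P,Q)-\varphi(P^0,Q^0)]$.
Define
\[
\Gamma_r(P,Q)=P+Q+(zr-1)PQ .
\]
This expression does not see the colour of a new node:
\begin{equation}\label{eq:blind}
\Gamma_r(1+zrP,\,Q)=\Gamma_r(P,\,1+zrQ)=1+zr\,\Gamma_r(P,Q).
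\end{equation}
We prove by induction on the length of the segment that
\begin{equation}\label{eq:invariant}
\delta(PQ)\succeq0,\qquad\text{and}\qquad\delta\Gamma_r\succeq0\ \text{ whenever $r\ge r_a$ for all nodes $a$ of the segment}.
\end{equation}
The first assertion, for all of $X$, is the lemma.

Both quantities vanish for the empty segment. Add a block on the left, let $a$ be its leftmost node, and write $\delta'$ for the longer segment. Since $\Gamma_r-\Gamma_{r_a}=z(r-r_a)PQ$, it is enough to check that $\delta'(PQ)\succeq0$ and $\delta'\Gamma_{r_a}\succeq0$. For a block with one node, \eqref{eq:blind} gives $\delta'\Gamma_{r_a}=zr_a\,\delta\Gamma_{r_a}\succeq0$, so only the first check is needed.

\smallskip\noindent\textbf{Case 1: a node of $D$.}
By \eqref{eq:omega}, $\delta'(PQ)$ equals $zr_a\,\delta(PQ)+\E[P-P^0]$ if $a$ is blue, and $zr_a\,\delta(PQ)+\E[Q-P^0]$ if $a$ is red. Now $P^0$ is the value of $\omega$ on the red free nodes of the segment, so $P\succeq P^0$. The set of blue free nodes has the same distribution as the set of red free nodes, so $\E Q\succeq\E P^0$ as well.

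\smallskip\noindent\textbf{Case 2: an unmatched free node.}
Averaged over the colour of $a$, the new product is $\frac12(P+Q)+zr_aPQ$. Hence
\[
\delta'(PQ)=\tfrac12\,\delta\Gamma_{r_a}+\tfrac12(1+zr_a)\,\delta(PQ)\succeq0 .
\]

\noindent\textbf{Case 3: a matched pair $a<b$.}
Put $\bar r=(r_a+r_b)/2$ and $r=r_ar_b/\bar r$, so that $r\ge r_b$. Averaged over the two colourings, the new product is $1+z\bar r(P+Q)+z^2r_ar_bPQ$. Hence
\[
\delta'(PQ)=z\bar r\,\bigl(\delta\Gamma_r+\delta(PQ)\bigr)\succeq0 .
\]
Let $\delta''$ refer to the segment with only $b$ added. The colour of $b$ is fair and independent of the colours to its right, so by Case 2 the assertions \eqref{eq:invariant} hold for $\delta''$. Since \eqref{eq:blind} holds for either colour of $a$, we get $\delta'\Gamma_{r_a}=zr_a\,\delta''\Gamma_{r_a}\succeq0$.
\end{proof}

\begin{lemma}[Transfer Lemma]\label{lem:transfer}
Every configuration satisfies
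\begin{equation}\label{eq:transfer}
T_{U,C,C'}(\bA\mid\bB)\succeq T_{U,\emptyset,D}(\bA,\bB\mid\emptyset).
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $|U|$. If both lists are empty, the Recolouring Lemma applies. Interchanging $(C,\bA)$ with $(C',\bB)$ changes neither side, so otherwise we may assume that $\bA=(F,\bA')$.

Replace $F$ by its interpolant on $U$. By part (c) of the Chain Lemma, no coefficient on the left of \eqref{eq:transfer} increases. The right side is unchanged, because it involves only the values of $F$ on $U$. If $U$ is empty, both sides are now zero. Otherwise, by linearity, we may assume that $F=\tau_p$ with $p\in U$.

Let $X=U+D$. For $y\in X$, let $R_y$ be the set of nodes of $X-y$ in the closed interval with endpoints $y$ and $p$. Let $c_y$ be the reciprocal of the product of the distances between consecutive nodes of $R_y+y$. Thus $R_p=\emptyset$ and $c_p=1$. Call $y$ \emph{reachable} if $R_y\subseteq U$. For every $S\subseteq U$,
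\begin{equation}\label{eq:move}
J(S+D)\,\tau_p=\sum_{\substack{y\in S+D\\ y\text{ reachable}}}c_y\,J(S+D+R_y)\,\tau_y\qquad\text{on }S+D .
\end{equation}
Indeed, a term vanishes if $R_y$ meets $S$. If $p\in S$, only the term $y=p$ remains. If $p\notin S$, let $a<p<b$ be the neighbours of $p$ in $(S+D)\cup\{0,1\}$. The remaining terms are $J(S+D)\frac{b-p}{b-a}\tau_a$ and $J(S+D)\frac{p-a}{b-a}\tau_b$, and \eqref{eq:tent} applies.

Substitute \eqref{eq:move} into the definition of $T_{U,C,C'}(\tau_p,\bA'\mid\bB)$, and collect the contribution of each reachable $y$. Only partitions with $R_y\subseteq S'$ contribute.

\smallskip\noindent\textbf{Case 1: $y\in D$.}
The contribution is
\begin{equation}\label{eq:case1}
c_y\,T_{U-R_y,\;C,\;C'+R_y}(\tau_y,\bA'\mid\bB).
\end{equation}
This configuration has fewer free nodes, since $p\in R_y$.

\smallskip\noindent\textbf{Case 2: $y\in U$.}
Write $S=S_0+y$, $S'=S_0'+R_y$, and $U_y=U-R_y-y$. By part (b) of the Chain Lemma, the contribution is
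\[
c_y\sum_{S_0+S_0'=U_y}J(S_0+D+R_y+y)\,J(S_0'+D+R_y)\,\Omega_{S_0+C}(\bA')\,\Omega_{S_0'+C'+R_y}(\bB).
\]
Apply part (b) of the Gap Lemma to the first factor, with $Y=S_0+D+R_y$. The term indexed by $R$ vanishes unless $R\subseteq S_0'$. The contribution is therefore
\begin{equation}\label{eq:case2}
c_y\sum_{R\subseteq\{x,x'\}\cap U_y}\beta_R\,T_{U_y-R,\;C,\;C'+R_y+R}(\bA'\mid\bB).
\end{equation}
These configurations also have fewer free nodes, since $y$ has been deleted.

\smallskip
The coefficients in \eqref{eq:case1} and \eqref{eq:case2} are nonnegative. They depend only on $U$, $D$, and $p$, as do the ranges of $y$ and $R$. We may therefore expand the right side of \eqref{eq:transfer} in the same way, with $C$, $C'$, $\bA'$, $\bB$ replaced by $\emptyset$, $D$, $(\bA',\bB)$, $\emptyset$. The induction hypothesis compares the two expansions term by term.
\end{proof}

\section{The Proof}

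\subsection{The Ellipsoid Maximizes}

We return to dimension $d\ge2$. Put $h=(f-g)/2$ and $m=(f+g)/2$. For $-1\le t\le1$, let $K_t$ be the set between the graphs of
\[
g_t=tm-h\qquad\text{and}\qquad f_t=tm+h .
\]
The function $f_t$ is a convex combination of $f$ and $-g$, so it is concave. Similarly $g_t$ is convex. Thus $K_t$ is a convex body of the same volume as $K=K_1$. The body $K_0$ is the \textbf{Steiner symmetral} of $K$.

\begin{lemma}[Symmetrization Lemma]\label{lem:steiner}
For every generic $\bx$, the function $t\mapsto\Phi^k_\bx(K_t)^{1/n}$ is even and concave on $[-1,1]$.
\end{lemma}

\begin{proof}
The function is even because $K_{-t}$ is the mirror image of $K_t$.

Call $u\in\R^n$ concave if it is the vector of values at $x_1,\dots,x_n$ of a concave function on their convex hull, and convex if $-u$ is concave. For $y\in\R^n$, let $\hat y_i$ and $\check y_i$ be the largest and smallest heights above $x_i$ in the convex hull of the points $(x_j,y_j)$. Then $\hat y$ is the least concave vector that is at least $y$, and $\check y$ is the greatest convex vector that is at most $y$.

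Let $B$ be the set of $i$ for which $x_i$ is a vertex of the convex hull of $\bx$, and let $I=\{1,\dots,k\}\setminus B$. If $i\in B$, then $(x_i,y_i)$ is always a vertex, and $\hat y_i=y_i=\check y_i$. If $i\in I$, then $x_i$ is interior to the convex hull of $\bx$. In that case, for almost every $y$, we have $\check y_i<\hat y_i$, and $(x_i,y_i)$ is a vertex if and only if $y_i\in\{\check y_i,\hat y_i\}$. Hence
\[
\Phi^k_\bx(K_t)=\sum_{S\subseteq I}\vol_n(Y_S),
\]
where $Y_S$ is the set of $y\in\prod_i[g_t(x_i),f_t(x_i)]$ such that $y=\hat y$ on $S$ and $y=\check y$ on $I\setminus S$.

Consider all triples $u,v,y\in\R^n$ such that $u$ is concave, $v$ is convex, $u=v$ on $B$, and
\[
g_t(x_i)\le v_i\le y_i\le u_i\le f_t(x_i)\qquad\text{for all }i.
\]
Record $y_i$ for $i\notin I$, and both $u_i$ and $v_i$ for $i\in I$. The recorded vectors form a nonempty compact convex set $M_t\subset\R^{n+|I|}$. Let $\pi_S$ be the projection that deletes $v_i$ for $i\in S$ and $u_i$ for $i\in I\setminus S$.

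We claim that $\pi_SM_t=Y_S$. A vector $w\in\pi_SM_t$ satisfies $v\le w\le u$ for its triple, so $v\le\check w\le w\le\hat w\le u$. Since $w=u$ on $S$ and $w=v$ on $I\setminus S$, it belongs to $Y_S$. Conversely, if $y\in Y_S$, then $(\hat y,\check y,y)$ is one of our triples, because $K_t$ is convex, and it projects to $y$.

For $i\in I$, let $Z_i$ be the sum of the unit segments in the directions of the coordinates $u_i$ and $v_i$. By (F1) and Minkowski linearity,
\[
\Phi^k_\bx(K_t)=\sum_{S\subseteq I}\vol_n(\pi_SM_t)=\frac{(n+|I|)!}{n!}\,V\bigl(M_t[n],(Z_i)_{i\in I}\bigr).
\]
The conditions on a triple are jointly convex in $(u,v,y,t)$. Consequently
\[
M_{(1-\alpha)s+\alpha t}\supseteq(1-\alpha)M_s+\alpha M_t\qquad(0\le\alpha\le1).
\]
Monotonicity of mixed volume and (F2) finish the proof.
\end{proof}

\begin{lemma}\label{lem:flat}
Let $n\ge d+2$. If $\Phi_\bx(K_t)$ is independent of $t$ for every generic $\bx$, then $m$ is affine.
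\end{lemma}

\begin{proof}
Since $K$ is closed and convex, $f$ and $g$ are continuous on each segment that joins an interior point of $\bar K$ to a boundary point. So it suffices to show that $m$ is affine on the interior of $\bar K$.

\smallskip\noindent\textbf{Case 1: $d\ge3$.}
Any interior point $x_1$ extends to a generic tuple whose convex hull has vertices $x_1,\dots,x_{n-1}$ and contains $x_n$. For $y\in\R^{n-1}$, let $\theta(y)$ be the length of the vertical chord above $x_n$ of the convex hull of the points $(x_i,y_i)$, $i<n$. Then $\theta$ is a seminorm, and it vanishes only if $y$ is the vector of values of an affine function. The $n$ points are in convex position exactly when the last one misses this chord. With $\mu=(m(x_i))_{i<n}$, we get
\[
\Phi_\bx(K_t)=\prod_{i=1}^n2h(x_i)-\int\theta(\eta+t\mu)\,d\eta ,
\]
where the integral is over $\prod_{i<n}[-h(x_i),h(x_i)]$.

The function $\theta(\eta+\mu)+\theta(\eta-\mu)-2\theta(\eta)$ is continuous and nonnegative, and by hypothesis its integral is zero. Taking $\eta=0$ gives $\theta(\mu)=0$. So $m$ agrees on $x_1,\dots,x_{n-1}$ with an affine function, and this function is already determined by $x_2,\dots,x_{n-1}$. Moving $x_1$ slightly, we see that $m$ is affine near $x_1$. A locally affine function on a connected open set is affine.

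\smallskip\noindent\textbf{Case 2: $d=2$.}
Suppose that $m$ is not affine on the interior of $\bar K$. After an affine change of abscissa, $[0,1]$ is interior to $\bar K$ and
\[
\mu=m(c)-(1-c)m(0)-c\,m(1)\ne0
\]
for some $c\in(0,1)$. Apply \eqref{eq:twochains} to $K_t$, and divide by $\sum_SJ(S)J(X-S)$. Let all $N\ge2$ nodes of $X$ tend to $c$, labelled from left to right, along a sequence for which the normalized weights of all the subsets $S$ converge.

The limiting weights have sum $1$. Those of $S=\emptyset$ and $S=X$ are zero, because if $a<a'$ are the first two nodes, then
\[
\frac{J(X)J(\emptyset)}{J(X-a)J(\{a\})}=\frac{a'-a}{a'(1-a)}\longrightarrow0 .
\]
Directly from its definition, $v_S(F)$ tends to $\bigl(F(c)/\tau_c(c)\bigr)^{|S|}/|S|!$, and for the functions $F$ in \eqref{eq:twochains} the convergence is bounded.

Write $\ell(i)=tm(i)+\eta_i$ for $i=0,1$. The values of $f_t-\ell$ and $\ell-g_t$ at $c$ have sum $2h(c)$. The limit of the normalized expression is therefore
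\[
\int_{-h(0)}^{h(0)}\!\int_{-h(1)}^{h(1)}\chi\bigl(h(c)-(1-c)\eta_0-c\eta_1+t\mu\bigr)\,d\eta_1\,d\eta_0,
\qquad
\chi(s)=\sum_{j=1}^{N-1}\alpha_js^j\bigl(2h(c)-s\bigr)^{N-j},
\]
where the $\alpha_j$ are nonnegative and not all zero. The polynomial $\chi$ is not constant, since $\chi(0)=0<\chi(h(c))$. As $\mu\ne0$, the integral is a polynomial in $t$ of the same degree as $\chi$. But it is a limit of constant functions of $t$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:space}]
An even concave function is largest at $0$. By the Symmetrization Lemma and \eqref{eq:fubini}, we have $q_{n,k}(K)\le q_{n,k}(K_0)$. Continuity and (F3) give the inequality of the theorem.

Suppose that equality holds with $k=n$. Then $q_n(K)=q_n(K_0)$ for every choice of vertical direction. By continuity in $\bx$, we have $\Phi_\bx(K_1)=\Phi_\bx(K_0)$ for every generic $\bx$. The Symmetrization Lemma then makes $\Phi_\bx(K_t)$ constant in $t$. By Lemma \ref{lem:flat} and (F4), $K$ is an ellipsoid.
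\end{proof}

\subsection{The Triangle Minimizes}

Let $d=2$. The \textbf{shaken body}
\[
K^\downarrow=\{(x,y):x\in\bar K,\ 0\le y\le f(x)-g(x)\}
\]
is convex and has the same area as $K$.

\begin{lemma}[Shaking Lemma]\label{lem:shake}
For $n\ge4$ we have $q_n(K)\ge q_n(K^\downarrow)$. The inequality is strict if some vertical line through the interior of $K$ contains two extreme points of $K$.
\end{lemma}

\begin{proof}
Fix a generic $\bx$, normalized as in \eqref{eq:twochains}. On $[0,1]$ define
\[
F=f-f(0)\lambda-f(1)\rho,\qquad G=g(0)\lambda+g(1)\rho-g .
\]
Both functions belong to $\cF$. For $i=0,1$, put $L_i=f(i)-g(i)>0$ and $s_i=f(i)-\ell(i)$. Then
\[
f-\ell=F+s_0\lambda+s_1\rho,\qquad \ell-g=G+(L_0-s_0)\lambda+(L_1-s_1)\rho .
\]
Expand \eqref{eq:twochains} by part (a) of the Chain Lemma, and integrate over $s_0$ and $s_1$ using
\[
\int_0^L\frac{s^j}{j!}\,\frac{(L-s)^{j'}}{j'!}\,ds=\frac{L^{j+j'+1}}{(j+j'+1)!}.
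\]
This integral depends only on $j+j'$, that is, on the total number of copies of $\lambda$ (or of $\rho$) in the two chains. The copies of $\lambda$ are counted by the exponent of $z$. Writing $T=T_{X,\emptyset,\emptyset}$, and $[z^j]$ for the coefficient of $z^j$, we obtain
\begin{equation}\label{eq:expand}
\Phi_\bx(K)=\sum_{i+i'+j+l=N}\frac{L_0^{j+1}L_1^{l+1}}{i!\,i'!\,(j+1)!\,(l+1)!}\;[z^j]\,T(F^i\mid G^{i'}).
\end{equation}
For $K^\downarrow$ the lengths $L_0$ and $L_1$ are the same, and the pair $(F,G)$ becomes $(F+G,0)$. By the binomial theorem, $\Phi_\bx(K^\downarrow)$ is given by \eqref{eq:expand} with $T(F^i,G^{i'}\mid\emptyset)$ in place of $T(F^i\mid G^{i'})$. The Transfer Lemma compares the two sums term by term. Thus $\Phi_\bx(K)\ge\Phi_\bx(K^\downarrow)$, and \eqref{eq:fubini} gives the inequality.

Now suppose that a vertical line as in the statement exists. The tuples with abscissas on both sides of it form a set of positive measure, and for these tuples $F$ and $G$ are positive on $(0,1)$. We show that the comparison is then strict for the term $i=N-1$, $i'=1$.

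For $a\in X$, let $\sigma_a$ be the height at $a$ of the chord of $G$ between the two neighbours of $a$ in $X\cup\{0,1\}$. Since $N\ge2$, we have $\sigma_a>0$. The coefficient of $\tau_a$ in the interpolant of $G$ on $X$ is the drop in slope at $a$, namely $(G(a)-\sigma_a)J(X-a)/J(X)$. By the Chain Lemma,
\begin{align*}
T(F^{N-1},G\mid\emptyset)&=\sum_{a\in X}\bigl(G(a)-\sigma_a\bigr)\,J(X-a)\,\Pi_{X-a}(F^{N-1}),\\
T(F^{N-1}\mid G)&=\sum_{a\in X}G(a)\,J(X-a)\,\Pi_{X-a}(F^{N-1}).
\end{align*}
The second sum is larger, because $\Pi_{X-a}(F^{N-1})=(N-1)!\,v_{X-a}(F)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
The statements about ellipses are contained in Theorem \ref{thm:space}.

Let $K$ be a convex polygon with at least four vertices, and take one of its diagonals to be vertical. The function $f-g$ bends only where $f$ or $g$ does, and the two ends of the diagonal produce a single bend. So $K^\downarrow$ is a polygon with fewer vertices than $K$. Repeated use of the Shaking Lemma gives $q_n(K)\ge q_n(\text{triangle})$. By continuity, the same holds for every planar convex body.

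If $K$ is not a triangle, it has at least four extreme points. Take a diagonal of the quadrilateral spanned by four of them to be vertical. Then $q_n(K)>q_n(K^\downarrow)\ge q_n(\text{triangle})$.
\end{proof}

\section{Explicit Bounds}

Valtr's formula for the triangle \cite{Va96} turns Theorem \ref{thm:plane} into a sharp numerical bound.

\begin{corollary}
For every planar convex body $K$ and every $n\ge4$,
\[
q_n(K)\ge\frac{2^n\,(3n-3)!}{\bigl((n-1)!\bigr)^3\,(2n)!},
\]
with equality only for triangles.
\end{corollary}

For example, six random points of a convex region are in convex position with probability at least $91/900$.

Our theorems also describe the random rectilinear drawing of $K_n$ on $n$ uniform points of a planar convex body $K$. Its expected number of convex $k$-gons is $\binom nkq_k(K)$. For every $4\le k\le n$, this is smallest exactly for triangles and largest exactly for ellipses. The case $k=4$ is Blaschke's statement about the expected number of crossings.

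Finally, let $H$ be the number of vertices of the convex hull of $n$ uniform points of a convex body $K\subset\R^d$. Then $\E\binom Hk=\binom nkq_{n,k}(K)$. By Theorem \ref{thm:space}, ellipsoids maximize every factorial moment of $H$, and hence $\E H^p$ for every positive integer $p$.

\section{Conclusion}

\subsection{Current and Future Work}

Both arguments rely on the convexity of the region. In the Symmetrization Lemma, it keeps the upper and lower hulls inside $K_t$. In the Transfer Lemma, it makes each interpolant a nonnegative combination of tents. The regions relevant to $\overline\nu^*$ have $q_4$ near $0.38$, far below the convex minimum of $2/3$, and our methods do not reach them.

\subsection{Open Problems}

\begin{enumerate}
\item Does the simplex minimize $q_n$ among convex bodies in $\R^d$ for $d\ge3$? For $n=d+2$ this is the classical simplex conjecture.
\item In the plane, does the triangle minimize $q_{n,k}$ for every $1<k<n$?
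\item Is the number of crossings in a random rectilinear drawing of $K_n$ in a convex region stochastically smallest for the triangle and largest for the ellipse? Blaschke's theorem compares the means, and Theorem \ref{thm:plane} compares the probabilities of the largest value.
\item Determine $\overline\nu^*$, and more generally the infimum of $q_n$ over all open planar regions of finite area.
\end{enumerate}

\end{document}
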